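\documentclass[a4paper,11pt]{article}
\usepackage{array,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\HH}{{\mathbb{H}}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\op}{\operatorname}
\newcommand{\Igu}{{\op{Igu}}}
\newcommand{\Vor}{{\op{Vor}}}
\newcommand{\Perf}{{\op{Perf}}}
\newcommand{\tr}{\op{tr}}
\newcommand{\Sp}{\op{Sp}}

\begin{document}

\title{Intersection numbers on toroidal compactifications of $\calA_4$
via short periods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute by hand the top intersection numbers of divisors on the
Igusa and second Voronoi compactifications of $\calA_4$, first found
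by Erdenberger, Grushevsky and Hulek. The moduli space of curves is
not used.
\end{abstract}

\section{Introduction}

Let $\calA_g$ be the coarse moduli space of complex principally
polarized abelian varieties of dimension $g$, and let $\calA_g^\Perf$
be its perfect cone compactification. We write $L$ for the class of
modular forms of weight $1$ and $D$ for the boundary divisor. In genus
$4$ this space is the Igusa compactification $\calA_4^\Igu$, and the
second Voronoi compactification maps to it by a birational morphism
$$
  \psi:\calA_4^\Vor\to\calA_4^\Igu
$$
whose exceptional divisor $E$ lies over a single point. By \cite{HS}
the classes $L,D$ form a basis of $\op{Pic}(\calA_4^\Igu)\otimes\QQ$,
and $L,\psi^*D,E$ form a basis of $\op{Pic}(\calA_4^\Vor)\otimes\QQ$.

We shall obtain all top intersection numbers of $L$ and $D$ at once.
For small $\varepsilon$ the number $(L-\varepsilon D)^{10}$ is, suitably
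normalized, the volume of the set of abelian varieties having no
nonzero period of squared length less than $\varepsilon$. Splitting
off the shortest period gives a one-term recursion for this volume.
The recursion shows which numbers vanish, and it reduces the others to
integrals of polynomials in at most three variables. As for $E$, it
comes from blowing up the vertex of the cone over
$\PP^3\times\PP^3\times\PP^3$.

The problem of finding these numbers goes back to Shepherd-Barron
\cite{SB}. For $g\le3$ they are contained in van der Geer's work
\cite{vdG1}. Erdenberger, Grushevsky and Hulek \cite{EGH1} settled
genus $4$. They used the extended Torelli map, the class of the Jacobian
locus \cite{HH}, Faber's program \cite{Fa} for intersection numbers on
$\overline{\calM}_4$ (which rests on the Witten--Kontsevich theorem),
and a second computer calculation for $E^{10}$. Their later paper
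\cite{EGH2} works directly on the boundary and treats the powers $D^N$
with $N<3g-3$; in genus $4$ this leaves out $LD^9$ and $D^{10}$. None
of these tools is needed below, and the arithmetic is written out. Apart
from the construction of the compactifications we rely on three
classical results: Siegel's volume of $\calA_g$, the basic properties
of the Monge--Amp\`ere measure of a bounded plurisubharmonic function,
and the formula for the second moment of a three-dimensional Voronoi
cell. We also point out a factor $2$ in the normalization of $E^{10}$
in \cite{EGH1} (Remark \ref{rem:two}).

Some of the ideas are borrowed from elsewhere. The metric in
Proposition \ref{prop:volume} is modelled on the envelopes of Berman
\cite{Be} and of Ross and Witt Nystr\"om \cite{RWN}. The unfolding in
Proposition \ref{prop:recursion} is that of Siegel's mean value
theorem, which Buser and Sarnak \cite{BuS} applied to short periods.
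For $k\le4$ the sets $P_k$ below are cells of the well-rounded retract
of Ash \cite{As}.

\section{The Igusa compactification}

Intersection numbers are taken on the coarse moduli space unless we say
otherwise; those on the stack are half as large. Put
$$
  a_k:=\langle L^kD^{10-k}\rangle_{\calA_4^\Igu}.
$$

\begin{theorem}\label{thm:igusa}
We have $a_9=a_8=a_7=a_5=a_4=a_2=0$, and the other numbers are
$$
\begin{array}{|c|c|c|c|c|}
\hline a_{10}&a_6&a_3&a_1&a_0\\
\hline \vphantom{\dfrac12}\frac1{907200}&-\frac1{3780}&
-\frac{1759}{1680}&\frac{1636249}{1080}&\frac{101449217}{1440}\\
\hline
\end{array}
$$
\end{theorem}

The proof is based on two propositions which hold in every genus. Let
$n=g(g+1)/2$ and $B[v]={}^tvBv$. A point $\tau=X+iY$ of the Siegel
space $\HH_g$ defines on the symplectic lattice $\ZZ^{2g}$ the
quadratic form
$$
  |v|^2=H_\tau[v]=\frac1{4\pi}\bigl(Y^{-1}[v'+Xv'']+Y[v'']\bigr),
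  \qquad v=(v',v''),
$$
compatibly with the action of $\Sp(2g,\ZZ)$. On the Lagrangian
sublattice $\Lambda=\ZZ^g\oplus0$ it restricts to $T_Y=(4\pi Y)^{-1}$.
The symplectic pairing satisfies $|\langle v,w\rangle|\le4\pi|v||w|$,
so for lattice vectors
\begin{equation}\label{eq:isotropic}
  |v|^2,\,|w|^2<\tfrac1{4\pi}\quad\Longrightarrow\quad
  \langle v,w\rangle=0 .
\end{equation}

Put $dd^c=\frac i{2\pi}\partial\bar\partial$,
$dX=\prod_{i\le j}dX_{ij}$ and
$dT=\prod_idT_{ii}\prod_{i<j}d(2T_{ij})$. If $\varphi(Y)$ is a convex
function with $d\varphi=-4\pi\tr(T(Y)\,dY)$, then
\begin{equation}\label{eq:MA}
  (dd^c\varphi)^n/n!=dX\,dT(Y),
\end{equation}
where $dT(Y)$ gives a set of matrices $Y$ the $dT$-volume of its image
under $Y\mapsto T(Y)$. This is the usual comparison of complex and real
Monge--Amp\`ere measures, see \cite[Lemma 2.2]{CGSZ}. The Petersson
metric on $L$ has weight $-\log\det Y$ and gives the invariant
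measure $dX\,dT_Y$. Let $\mu_g$ be half the induced measure on
$\calA_g$ (the half accounts for $-1$), and let $\mu_0$ give mass
$1$ to the point $\calA_0$. Siegel's volume formula (\cite{Si}; cf.\
\cite{vdG2} for this normalization) says that
$\mu_g(\calA_g)=\prod_{j=1}^g\frac{|\zeta(1-2j)|}{2\,(2j-1)!!}$. Thus
the numbers $\ell_g=n!\,\mu_g(\calA_g)$ begin with
\begin{equation}\label{eq:siegel}
  \ell_0=1,\quad \ell_1=\tfrac1{24},\quad \ell_2=\tfrac1{2880},\quad
  \ell_3=\tfrac1{181440},\quad \ell_4=\tfrac1{1814400}.
\end{equation}

\begin{proposition}\label{prop:volume}
Let $g\ge2$, let $0<\varepsilon<\frac1{4\pi}$ be rational, and let
$\calA_g^{\ge\varepsilon}\subset\calA_g$ be the set where
$|v|^2\ge\varepsilon$ for all nonzero $v\in\ZZ^{2g}$. Then
$$
  \langle(L-\varepsilon D)^n\rangle_{\calA_g^\Perf}
  =2\,n!\;\mu_g(\calA_g^{\ge\varepsilon}).
$$
\end{proposition}

\begin{proof}
We shall modify the Petersson metric outside $\calA_g^{\ge\varepsilon}$.
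For positive definite forms $T,H$ on $\RR^d$ let
$$
  \delta(T,H)=\tr(H^{-1}T)-\log\det(H^{-1}T)-d\ \ge0 .
$$
This is a proper, strictly convex function of $T$ whose only critical
point is $T=H$. Let $R_d$ be the convex set of positive definite forms
which are $\ge\varepsilon$ on $\ZZ^d\setminus0$, and put
$$
  u(\tau)=\min_{T\in R_{2g}}\delta(T,H_\tau),\qquad
  u_0(Y)=\min_{T\in R_g}\delta(T,T_Y).
$$
The function $u$ is $\Sp(2g,\ZZ)$-invariant, so $\Phi=-\log\det Y-u$
is the weight of a metric on $L$ over $\calA_g$. Let $T(Y)$ be the
unique minimizer for $u_0$. The function
\begin{equation}\label{eq:phi}
  \varphi(Y)=-\log\det Y-u_0(Y)
  =\max_{T\in R_g}\bigl(\log\det(4\pi T)-4\pi\tr(TY)+g\bigr)
\end{equation}
is convex, and $d\varphi=-4\pi\tr(T(Y)\,dY)$.

We first compare $\Phi$ with $\varphi$. Split $\RR^{2g}$ into
$\Lambda_\RR$ and its $H_\tau$-orthogonal complement. The inequality
$\det T\le\det T_{11}\det T_{22}$ for the diagonal blocks gives
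$u\ge u_0$. Since $R_g$ is stable under adding positive semidefinite
forms, the gradient $T_Y^{-1}-T(Y)^{-1}$ at the minimizer is positive
semidefinite, that is, $T(Y)\ge T_Y$. Hence for $C\ge1$ the form
$$
  T_C[v]=T(Y)[v'+Xv'']+\tfrac C{4\pi}Y[v'']
$$
is $\ge H_\tau$. It is $\ge\varepsilon$ on $\Lambda\setminus0$, and
$\delta(T_C,H_\tau)=u_0+g(C-1-\log C)$. Taking $C=1$, respectively $C$
large, we find:
\begin{itemize}
\item[(a)] $\Phi=\varphi$ if $|v|^2\ge\varepsilon$ for all lattice
vectors $v\notin\Lambda$;
\item[(b)] $\Phi-\varphi$ is bounded wherever $Y$ is bounded below by
a fixed positive definite matrix.
\end{itemize}

By (\ref{eq:isotropic}), each point of $\calA_g$ has a representative
$\tau$ for which all lattice vectors with $|v|^2\le\varepsilon$ lie in
$\Lambda$. Near it (a) applies, so $\Phi$ is plurisubharmonic, and
$\calA_g^{\ge\varepsilon}$ is given by $T_Y\in R_g$. If $T_Y\in R_g$,
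then $T(Y)=T_Y$. Otherwise $T(Y)$ lies in the boundary of $R_g$, which
has measure zero. By (\ref{eq:MA}) the measure $(dd^c\Phi)^n/n!$ on
$\calA_g$ is therefore the restriction of $2\mu_g$ to
$\calA_g^{\ge\varepsilon}$.

Now consider a point of $D$. It comes from the toric chart of some
maximal cone $\sigma$, which is spanned by the matrices $v\,{}^tv$ for
the minimal vectors $v$ of a perfect form $T_\sigma$ of minimum $1$. In
this chart the standard trivialization of $L$ extends, and $D$ is the
$\QQ$-divisor of $q=\exp(2\pi i\tr(T_\sigma\tau))$. Near the point we
can write $Y=Y_0+S$, with $S\in\sigma$ and $Y_0$ in a compact set of
positive definite matrices (see \cite[Chapters I and III]{AMRT}). For
$T\in R_g$ we have $\tr(TS)\ge\varepsilon\tr(T_\sigma S)$, with
equality for $T=\varepsilon T_\sigma$. So (\ref{eq:phi}) gives
$$
  \log\det(4\pi\varepsilon T_\sigma)+g\ \le\
  \varphi(Y)+4\pi\varepsilon\tr(T_\sigma Y)\ \le\
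  \varphi(Y_0)+4\pi\varepsilon\tr(T_\sigma Y_0).
$$
Together with (b) this shows that $\Phi-\varepsilon\log|q|^2$ is
bounded. In other words, $\Phi$ defines a bounded metric on
$L-\varepsilon D$.

Pull this metric back to a smooth projective toroidal compactification
of a level cover. Being bounded, its weights extend
plurisubharmonically across the boundary. The Monge--Amp\`ere measure of
such a metric puts no mass on proper analytic subsets, and its total
mass is the top self-intersection number of the line bundle (\cite{BT};
see also \cite[Section 1.1]{CGSZ}). This proves the formula.
\end{proof}

To compute the volume we record the periods already split off by a
Gram matrix. For a positive definite form $B$ on $\RR^k$ let
$\|y\|_B^2=\min_{z\in\ZZ^k}B[y+z]$. The Voronoi cell
$V(B)=\{y:B[y]=\|y\|_B^2\}$ is a fundamental domain for $\ZZ^k$. Put
$$
  \gamma_B(y)=\max_{m\ge1}\frac{2-\|my\|_B^2}{m^2},\qquad
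  B_y[(z,s)]=B[z+sy]+\gamma_B(y)s^2 ,
$$
where $m$ is an integer. Some multiple of $y$ is close to $\ZZ^k$, so
$0<\gamma_B(y)\le2$. Thus $B_y$ is a positive definite form on
$\RR^{k+1}$, of determinant $\gamma_B(y)\det B$. Let $P_0$ consist of
the form in no variables, with determinant $1$ and mass $1$, and define
inductively
$$
  P_{k+1}=\{B_y: B\in P_k,\ y\in V(B)\},\qquad dB_y=\det B\;dB\,dy .
$$
These spaces have finite mass, since $\det B\le2^k$ on $P_k$.

For $0\le k\le g$ and $h=g-k$ consider the triples
$$
  B\in P_k,\qquad \tau\in\HH_h,\qquad
  x\in\op{Hom}(\ZZ^{2h},\RR^k/\ZZ^k)
$$
modulo $\Sp(2h,\ZZ)$, with the measure
$(\det B)^{h+1}dB\,d\mu_h\,dx$, where $dx$ is the Haar probability
measure. Let $Q_k(\varepsilon)$ be the measure of the set of triples
satisfying
\begin{equation}
  2|w|^2+\varepsilon\|x(w)\|_B^2\ge2\varepsilon
  \quad\text{for all }w\in\ZZ^{2h}\setminus0. \tag{$*_\varepsilon$}
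\end{equation}
Then $Q_0(\varepsilon)=\mu_g(\calA_g^{\ge\varepsilon})$, the function
$Q_g$ is constant, and
$$
  Q_k(0)=\mu_h(\calA_h)\,I_k,\qquad\text{where}\quad
  I_k=\int_{P_k}(\det B)^{h+1}dB .
$$

\begin{proposition}\label{prop:recursion}
For $k<g$ and $0<\varepsilon<\frac1{4\pi}$ we have
$$
  Q_k(\varepsilon)=Q_k(0)-\frac14\int_0^\varepsilon
  \rho^{\,g-k-1}Q_{k+1}(\rho)\,d\rho .
$$
\end{proposition}

\begin{proof}
For primitive $w$ let $\rho(w)=2|w|^2/\gamma_B(x(w))\ge|w|^2$. The
inequality $(*_\varepsilon)$ holds for all nonzero multiples of $w$ if
and only if $\rho(w)\ge\varepsilon$. Almost everywhere the minimum of
$\rho(w)$ is attained at exactly one pair $\pm w$, because
$|w_1|^2/|w_2|^2$ is a nonconstant real analytic function of $\tau$
when $w_1,w_2$ are independent. The group $\Sp(2h,\ZZ)$ is transitive
on primitive vectors, so we may move $w$ to the first basis vector $e$.
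It follows that $Q_k(0)-Q_k(\varepsilon)$ is half the measure of the set
\begin{equation}\label{eq:unfolded}
  \{(B,\tau,x):\ \rho:=\rho(e)<\varepsilon
  \text{ and }(*_\rho)\text{ holds}\},
\end{equation}
where $\tau$ is now taken modulo the stabilizer of $e$. This group does
not contain $-1$, and the measure in $\tau$ is $dX\,dT_Y$.

Let $t=|e|^2$ and let $\tau'=X'+iY'\in\HH_{h-1}$ be the lower right
block of $\tau$. Write
$$
  T_Y=\begin{pmatrix}t&t\,{}^t\alpha\\
  t\alpha&T_{Y'}+t\alpha\,{}^t\alpha\end{pmatrix},\qquad
  X=\begin{pmatrix}\theta&{}^t\beta\\ \beta&X'\end{pmatrix},\qquad
  \xi=(\alpha,\ \beta+X'\alpha),
$$
and regard $\xi$ as a linear form on $\ZZ^{2h-2}$. On the symplectic
orthogonal $e^\perp=\ZZ e\oplus\ZZ^{2h-2}$ we then have
$$
  |me+w'|_\tau^2=t\,(m+\xi(w'))^2+|w'|_{\tau'}^2 .
$$
Modulo the stabilizer, $\theta$ and the coefficients of $\xi$ range
over $[0,1)$, and $dX\,dT_Y$ becomes
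$(2t)^{h-1}dt\,d\theta\,d\xi\,d\mu_{h-1}(\tau')$. For $h\ge2$ the half
contained in $\mu_{h-1}$ accounts for the identification of $\xi$ with
$-\xi$.

Represent $x(e)$ by $y\in V(B)$, so that $2t=\rho\,\gamma_B(y)$, and put
$$
  x'(w')=\bigl(x(w')-\xi(w')y,\ \xi(w')\bigr)\in\RR^{k+1}/\ZZ^{k+1}.
$$
For each $y$ the homomorphism $x'$ is Haar distributed. For
$w=me+w'$ and $z\in\ZZ^k$ the definition of $B_y$ gives, with
compatible lifts of $x$ and $x'$,
$$
  2|w|^2+\rho\,B[x(w)+z]=2|w'|^2+\rho\,B_y[x'(w')+(z,m)].
$$
So $(*_\rho)$ for the vectors in $e^\perp\setminus\ZZ e$ is exactly
$(*_\rho)$ for the triple $(B_y,\tau',x')$. For the other vectors it
holds automatically: on $\ZZ e$ by the definition of $\rho$, and
outside $e^\perp$ because there $|w|^2\ge\frac1{4\pi}>\rho$ by
(\ref{eq:isotropic}). Finally,
$$
  (\det B)^{h+1}(2t)^{h-1}\,dB\,dy\,dt
  =\tfrac12\,\rho^{h-1}(\det B_y)^h\,dB_y\,d\rho .
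$$
Hence (\ref{eq:unfolded}) has measure
$\frac12\int_0^\varepsilon\rho^{h-1}Q_{k+1}(\rho)\,d\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:igusa}]
Let $g=4$. Applying the recursion four times gives
$$
  Q_0(\varepsilon)=Q_0(0)-\frac{Q_1(0)}{16}\varepsilon^4
  +\frac{Q_2(0)}{336}\varepsilon^7-\frac{Q_3(0)}{5760}\varepsilon^9
  +\frac{Q_4(0)}{46080}\varepsilon^{10}.
$$
By Proposition \ref{prop:volume} this polynomial equals
$\frac12\sum_ka_k\frac{(-\varepsilon)^{10-k}}{k!\,(10-k)!}$. This proves
the vanishing statement and shows that
\begin{equation}\label{eq:ak}
  a_{10}=2\ell_4,\quad a_6=-3\ell_3I_1,\quad a_3=-30\ell_2I_2,\quad
  a_1=126\ell_1I_3,\quad a_0=\tfrac{315}2I_4 .
\end{equation}
It remains to evaluate the $I_k$.

If $k\le3$ and $B$ has diagonal entries $2$, then rounding one
Gram--Schmidt coordinate after another shows that
$B[y]\le k/2\le3/2$ on $V(B)$. The maximum defining $\gamma_B(y)$ is
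then attained at $m=1$, and $B_y$ is the matrix $B$ bordered by the
column $By$ and the diagonal entry $2$. By induction, for $k\le4$ the
matrices in $P_k$ have diagonal entries $2$, and $dB$ is Lebesgue
measure in the entries $b_{ij}$ with $i<j$. In particular
$$
  I_1=2^4,\qquad I_2=\int_{-1}^1(4-b^2)^3\,db=\frac{3518}{35}.
$$

For $B\in P_2$ the Voronoi cell is cut out by the vectors $\pm e_1$,
$\pm e_2$ and $\pm e_1\pm e_2$. Hence $P_3$ is given by $|b_{ij}|\le1$
and $|b_{13}\pm b_{23}|\le2\pm b_{12}$. Let $a,b,c$ be the absolute
values of $b_{23},b_{13},b_{12}$, and put
$$
  p=b_{12}b_{13}b_{23},\qquad s_j=a^j+b^j+c^j,\qquad
  r=a^2b^2+b^2c^2+c^2a^2 .
$$
Then $P_3$ is the cube $[-1,1]^3$ without the four corners where $p<0$
and $s_1>2$. With
$$
  \Delta=\det B=8-2s_2+2p,\qquad M=12\,\Delta\int_{V(B)}B[y]\,dy
$$
we have
$$
  I_3=\int_{P_3}\Delta^2,\qquad
  I_4=\int_{P_3}\Delta^2\int_{V(B)}(2-B[y])\,dy
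  =2I_3-\frac1{12}\int_{P_3}\Delta M .
$$

The second moment $M$ is given by a formula of Barnes and Sloane
\cite{BaS}. Suppose that $v_1,v_2,v_3$ is a basis of $\ZZ^3$, that
$v_0=-v_1-v_2-v_3$, and that the numbers $\rho_{ij}=-{}^tv_iBv_j$ are
nonnegative for $i\ne j$. Then
$$
  M=\Delta\sum\rho_{01}+2\sum\rho_{01}\rho_{23}\rho_{02}\rho_{13}
  +\sum\rho_{01}\rho_{02}\rho_{03}(\rho_{12}+\rho_{13}+\rho_{23}),
$$
where the sums run over the $6$, $3$ and $4$ distinct terms obtained by
permuting the indices. After changing signs and permuting the $e_i$, we
may assume that all $b_{ij}$ with $i<j$ are $\le0$ if $p\le0$, and that
they are all positive and $c\le a,b$ if $p>0$. We then take
$$
\begin{array}{|c|c|c|c|}
\hline &v_1,v_2,v_3&\rho_{23},\rho_{13},\rho_{12}&
\rho_{01},\rho_{02},\rho_{03}\\
\hline p\le0&e_1,\ e_2,\ e_3&a,\ b,\ c&2-b-c,\ 2-a-c,\ 2-a-b\\
p>0&-e_1,\ e_2,\ e_1-e_3&a-c,\ 2-b,\ c&b-c,\ 2-a,\ 2-a-b+c\\
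\hline
\end{array}
$$
Substitution gives $M=M_0$ for $p\le0$ and $M=M_0+M_1$ for $p>0$, where
\begin{align*}
  M_0&=48-20s_2+4s_3+2r+p\,(24-6s_1),\\
  M_1&=12abc^2-4(a+b)c^3+2c^4 .
\end{align*}
There are three regions to integrate over.

\smallskip\noindent\emph{The cube.} Terms odd in $p$ contribute
nothing. The mean values of
$s_2$, $s_2^2$, $s_3$, $s_2s_3$, $r$, $s_2r$, $p^2$, $p^2s_1$ are
$1$, $\frac{19}{15}$, $\frac34$, $1$, $\frac13$, $\frac{23}{45}$,
$\frac1{27}$, $\frac1{12}$. Therefore
\begin{align*}
  \int\Delta^2&=8\left(64-32+\tfrac{76}{15}+\tfrac4{27}\right)
  =\tfrac{40192}{135},\\
  \int\Delta M_0&=8\left(\tfrac{760}3-\tfrac{2492}{45}+\tfrac79\right)
  =\tfrac{23848}{15}.
\end{align*}

\smallskip\noindent\emph{A corner.} Let $t,\sigma_2,\sigma_3$ be the
elementary symmetric functions of $1-a$, $1-b$, $1-c$. The corner is the
simplex $t<1$, and on it
\begin{align*}
  \Delta&=6t-2t^2+2\sigma_2+2\sigma_3,\\
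  M_0&=20t+2t^2-4t^3+(10+2t)\sigma_2+(6+2t)\sigma_3+2\sigma_2^2 .
\end{align*}
On the triangle $t=1$ a monomial with exponents $i,j,k$ has mean value
$2\,i!\,j!\,k!/(i+j+k+2)!$. So
$\sigma_2$, $\sigma_3$, $\sigma_2^2$, $\sigma_2\sigma_3$, $\sigma_3^2$,
$\sigma_2^3$, $\sigma_2^2\sigma_3$ have mean values
$\frac14$, $\frac1{60}$, $\frac1{15}$, $\frac1{210}$, $\frac1{2520}$,
$\frac{31}{1680}$, $\frac1{720}$. Averaging over the level sets of $t$
we get
\begin{align*}
  \int\Delta^2&=\int_0^1\left(36t^2-18t^3+\tfrac83t^4-\tfrac2{21}t^5
  +\tfrac1{630}t^6\right)\tfrac{t^2}2\,dt=\tfrac{10363}{4536},\\
  \int\Delta M_0&=\int_0^1\left(120t^2-3t^3-\tfrac{132}5t^4
  +\tfrac{44}7t^5-\tfrac7{20}t^6+\tfrac1{140}t^7\right)
  \tfrac{t^2}2\,dt=\tfrac{36857}{3600}.
\end{align*}

\smallskip\noindent\emph{The region $p>0$.} It consists of twelve
copies of the set $\{a,b\in[0,1],\ 0\le c\le\min(a,b)\}$, on which
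$$
  \int a^ib^jc^k=\frac1{(k+1)(i+j+k+3)}
  \left(\frac1{i+k+2}+\frac1{j+k+2}\right).
$$
On one copy $M_1$, $s_2M_1$, $pM_1$ thus have integrals
$\frac17$, $\frac{59}{252}$, $\frac{43}{840}$, and so
$$
  \int_{p>0}\Delta M_1
  =12\left(\tfrac87-\tfrac{59}{126}+\tfrac{43}{420}\right)
  =\tfrac{979}{105}.
$$

Adding up, we obtain
\begin{align*}
  I_3&=\frac{40192}{135}-4\cdot\frac{10363}{4536}
  =\frac{1636249}{5670},\\
  I_4&=2I_3-\frac1{12}\left(\frac{23848}{15}
  -4\cdot\frac{36857}{3600}+\frac{979}{105}\right)
  =\frac{101449217}{226800}.
\end{align*}
The table now follows from (\ref{eq:siegel}) and (\ref{eq:ak}).
\end{proof}

\begin{remark}
For any $g\ge2$, Proposition \ref{prop:recursion} shows that
$Q_0(\varepsilon)$ involves only the powers $\varepsilon^N$ with
$N=g+(g-1)+\dots+(h+1)=n-h(h+1)/2$, where $0\le h\le g$. By Proposition
\ref{prop:volume} it follows that
$\langle L^kD^{n-k}\rangle_{\calA_g^\Perf}=0$ unless $k=\dim\calA_h$
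for some $h\le g$. This was conjectured in \cite[Conjecture 1.2]{EGH2}.
\end{remark}

\section{The Voronoi compactification}

Let $F=\psi^*D$ and put
$$
  a_{k,l}:=\langle L^kE^lF^{10-k-l}\rangle_{\calA_4^\Vor}.
$$

\begin{theorem}\label{thm:voronoi}
We have $a_{k,0}=a_k$, and $a_{k,l}=0$ for $1\le l\le9$. On the stack
$$
  E^{10}=-\frac{1680}{1152}=-\frac{35}{24},
$$
and on the coarse moduli space $E^{10}$ is twice this number.
\end{theorem}

\begin{proof}
The first two statements follow from the projection formula, because
$\psi$ is birational and $\psi(E)$ is a point.

This point corresponds to the perfect cone $\sigma$ of the root lattice
$D_4$, and $\psi$ is given by the star subdivision of $\sigma$ at the
sum of its generators (see \cite{ER}, \cite{HS}). Identify $\ZZ^4$
with $D_4$, and let $N$ be the lattice of symmetric tensors in
$D_4\otimes D_4$. The cone $\sigma$ is spanned by the twelve tensors
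$v\otimes v$ with $v=e_i\pm e_j$. These generate $N$. Indeed, if
$\alpha_0,\dots,\alpha_3$ are simple roots with $\alpha_0$ the central
one, then the squares of the roots $\alpha_0$, $\alpha_i$,
$\alpha_0+\alpha_i$ and $\alpha_0+\alpha_i+\alpha_j$, for distinct
$i,j\in\{1,2,3\}$, already do so.

As is well known, the twelve roots $e_i\pm e_j$ with $i<j$ fall into
three orthogonal frames, one of which is $\{e_1\pm e_2,\,e_3\pm e_4\}$.
The sum of $v\otimes v$ over each frame is the same tensor
$\eta=2\sum e_i\otimes e_i$. The two relations so obtained span a
saturated sublattice of $\ZZ^{12}$, and $N$ has rank $10$, so they
generate all relations. The dual lattice of $N$ is therefore
$$
  \{m\in\ZZ^{12}:\ m_1+\dots+m_4=m_5+\dots+m_8=m_9+\dots+m_{12}\}.
$$
The dual cone of $\sigma$ is given by $m_i\ge0$, and the common value
of the three sums is $\langle m,\eta\rangle$. Thus the toric variety of
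$\sigma$ is the affine cone over the Segre embedding of
$\PP^3\times\PP^3\times\PP^3$, graded by $\eta$, and the star
subdivision is the blow-up of the vertex. Its exceptional divisor
$\widetilde E=(\PP^3)^3$ has normal bundle $\mathcal O(-1,-1,-1)$,
whence
$$
  \widetilde E^{10}=-\frac{9!}{3!\,3!\,3!}=-1680 .
$$

Near $E$ the stack is the quotient of this blow-up by
$\op{Aut}(D_4)=W(F_4)$, a group of order $1152$. This gives the number
on the stack. Since the root system is irreducible, only $\pm1$
preserve each of the twelve root lines. Hence $W(F_4)/\pm1$ acts
faithfully on $\widetilde E$, and the map to the coarse moduli space
has degree $576$ and is unramified at the general point of
$\widetilde E$. So there $E^{10}=-1680/576$.
\end{proof}

\begin{remark}\label{rem:two}
In \cite{EGH1} the $a_k$ are computed on the coarse moduli space, while
$E^{10}$ is obtained by dividing by the full order $1152$, although
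$-1$ acts trivially. The value $-35/24$ given there is thus the number
on the stack. In the normalization of Theorem \ref{thm:igusa} one has
$a_{0,10}=-35/12$.
\end{remark}

\end{document}
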